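\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}

\title{The Payne--P\'olya--Weinberger conjecture for consecutive Laplacian eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is proved that the Dirichlet eigenvalues of every planar domain satisfy $\lambda_{m+1}/\lambda_m\le j_{1,1}^2/j_{0,1}^2=2.5387\ldots$ for all $m$, as conjectured by Payne, P\'olya and Weinberger. The corresponding sharp bound is also obtained in $\R^3$ and in the hyperbolic spaces of dimensions two and three. For $m\le 3$ it is obtained in every Hadamard manifold, of any dimension and with no lower bound on the curvature. The proofs use neither symmetrization nor isoperimetric inequalities.
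\end{abstract}

\section{Introduction}

Let $M$ be a Hadamard manifold of dimension $n\ge2$ and let $U\subset M$ be a bounded open set. The problem
\begin{equation}\label{eq}
\Delta u+\lambda u=0\ \text{ in } U,\qquad u=0\ \text{ on }\partial U
\end{equation}
has eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. A basic question is which estimates for \eqref{eq} are universal, in the sense that they require no information about $U$ or $M$ except the dimension.

For the eigenfunctions, L. P. Bonorino, P. K. Klaser and M. Telichevesky \cite{BKT}, continuing work of A. Cianchi and V. G. Maz'ya \cite{CM}, deduced from an isoperimetric inequality the universal bound $\|u\|_\infty\le C(n,p)\lambda^{n/2p}\|u\|_p$, $p\ge 2$. In $\R^n$ the sharp form of this bound follows from a comparison theorem of G. Chiti \cite{Ch}, whose best known application concerns the eigenvalues.

In 1956, L. E. Payne, G. P\'olya and H. F. Weinberger \cite{PPW} proved that $\lambda_{m+1}\le3\lambda_m$ for planar domains; in $\R^n$ their method gives the constant $1+4/n$ \cite{Th}. The conjecture that bears their names asserts that no such ratio exceeds the first ratio of a ball:
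\begin{equation}\label{ppw}
\frac{\lambda_{m+1}}{\lambda_m}\le C_n:=\frac{j_{n/2,1}^2}{j_{n/2-1,1}^2}\qquad\text{for all } m\ge1.
\end{equation}
Here $j_{\nu,l}$ is the $l$-th positive zero of the Bessel function $J_\nu$. Using Chiti's theorem, M. S. Ashbaugh and R. D. Benguria \cite{AB1} proved the case $m=1$. They obtained $m=2,3$ by applying it to the nodal domains of a second eigenfunction \cite{AB2}. To our knowledge, every case $m\ge4$ has remained open, even in the plane; see \cite{As}.

In hyperbolic space the sharp bound for $\lambda_2$ in terms of $\lambda_1$ is due to Benguria and H. Linde \cite{BL}. For variable curvature N. Edelen \cite{Ed} obtained a bound that loses a factor depending on the diameter and on a lower bound for the Ricci curvature. This loss is not removed by the recent solution of the Cartan--Hadamard conjecture \cite{CGW,OAI}.

Here we prove \eqref{ppw} for all $m$ in $\R^2$, which is the original conjecture, and also in $\R^3$, $\mathbb H^2$ and $\mathbb H^3$. Level set arguments treat one eigenfunction at a time. We replace them by an inequality between quadratic forms that holds for all functions, and hence on the whole span of the first $m$ eigenfunctions. A topological argument then produces a test function orthogonal to this span.

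The same inequality holds in variable curvature. It yields the sharp bound for $\lambda_2$, and \eqref{ppw} for $m\le3$, in all Hadamard manifolds. The domains may have infinite volume, so these results apply to the manifolds with discrete spectrum found by H. Donnelly and P. Li \cite{DL}. For $m\ge4$ we do not prove \eqref{ppw} when $n\ge4$ or when the curvature is variable; for $n\ge 3$ we obtain a larger universal constant instead.

\section{Main result}

To include unbounded sets, we define the eigenvalues variationally.

\begin{definition}
For a nonempty open set $U\subset M$ and $m\ge1$, let
$$\lambda_m(U)=\inf_{V}\ \max_{0\ne f\in V}\frac{\int|\nabla f|^2}{\int f^2},$$
where $V$ runs over the $m$-dimensional subspaces of $C_c^\infty(U)$.
\end{definition}

These are the Dirichlet eigenvalues, counted with multiplicity, whenever the spectrum of $U$ is discrete.

\begin{theorem}\label{main}
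Let $M$ be the Euclidean space or a hyperbolic space of dimension $n\in\{2,3\}$. For every nonempty open set $U\subset M$ and every $m\ge1$,
$$\lambda_{m+1}(U)\le C_n\,\lambda_m(U).$$
If $U$ is bounded and connected, equality holds only when $M=\R^n$, $m=1$ and $U$ is a ball, up to a set of zero capacity.
\end{theorem}

The constant cannot be lowered for any $m$. This is seen by taking $m$ small balls of equal radius, which may be joined by thin tubes.

\subsection{Lemmata}

The first two lemmas hold in any Hadamard manifold $M$. Given $o\in M$ and an orthonormal basis of $T_oM$, we write $r=d(o,\cdot)$ and $\omega=r^{-1}\exp_o^{-1}\in\Sp^{n-1}$ for the polar coordinates, and $B_R=\{r<R\}$. Let $S_k(r)=\sinh(kr)/k$ for $k>0$ and $S_0(r)=r$. If the sectional curvature is at most $-k^2$, the comparison theorems give
\begin{equation}\label{comp}
\Delta r\ge(n-1)\frac{S_k'}{S_k},\qquad |\nabla\omega|^2:=\sum_i|\nabla\omega_i|^2\le\frac{n-1}{S_k^2}.
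\end{equation}
The second inequality is an equality throughout $B_R$ only if the metric there is $dr^2+S_k^2d\omega^2$.

Let $\sigma_1,\dots,\sigma_n$ be Hermitian matrices of size $N=2^{\lfloor n/2\rfloor}$ satisfying $\sigma_i\sigma_j+\sigma_j\sigma_i=2\delta_{ij}$. For $n=2,3$ we take the Pauli matrices. The matrix $\sigma(\xi)=\sum\xi_i\sigma_i$ is unitary when $|\xi|=1$. We regard $\C^N$ as $\R^{2N}$, with real inner product $\langle\cdot,\cdot\rangle$. Quadratic forms are extended to vector-valued functions by summing over the real components.

For $\dim E=1$ the next lemma is Weinberger's center of mass argument \cite{We}. The matrix $T$ in its proof is a version of the spectral localizer used in the theory of topological insulators \cite{Lo}.

\begin{lemma}\label{center}
Let $E\ne\{0\}$ be a finite-dimensional space of real functions in $L^2(M)$. Let $g:[0,\infty)\to[0,1]$ be continuous and equal to $1$ for large $r$. Then there are $o\in M$, an orthonormal basis of $T_oM$ and $0\ne u\in E\otimes\C^N$ such that every component of $g(r)\sigma(\omega)u$ is orthogonal to $E$.
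\end{lemma}

\begin{proof}
Fix $x_0\in M$ and an orthonormal frame that is parallel along the rays from $x_0$. Let $m=\dim E$, let $\Pi$ be the orthogonal projection onto $E\otimes\C^N$, and define on this space the Hermitian operator
$$T(o)u=\Pi\big(g(r)\sigma(\omega)u\big),$$
where the polar coordinates are centered at $o$. By dominated convergence, $T$ is continuous in $o$.

Take $o=\exp_{x_0}(-\tau\xi)$ with $|\xi|=1$ and $\tau>0$. Then $\omega(x_0)=\xi$. Since $\exp_o^{-1}$ is $1$-Lipschitz, $|\omega(x)-\xi|\le2d(x,x_0)/\tau$. Hence
$$T(\exp_{x_0}(-\tau\xi))\longrightarrow I_m\otimes\sigma(\xi)\quad\text{as }\tau\to\infty,$$
uniformly in $\xi\in\Sp^{n-1}$. Suppose that $T(o)$ is invertible for every $o$. Then $T$ extends $I_m\otimes\sigma$ to a continuous family of invertible Hermitian matrices on a closed $n$-ball.

If $n$ is even, the $\sigma_i$, and therefore $T$, are block off-diagonal. A block of $I_m\otimes\sigma$ is thus null-homotopic through invertible matrices. For $n=2$ this is impossible, because its determinant $(\xi_1\pm i\xi_2)^m$ has nonzero winding number.

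If $n$ is odd, the positive eigenspaces of $I_m\otimes\sigma$ form a bundle over $\Sp^{n-1}$ that extends to the ball and so is trivial. For $n=3$ this is impossible, because it is the sum of $m$ copies of the Hopf bundle and has Chern number $\pm m$.

For larger $n$ the same two objects represent $m$ times a generator of $\pi_{n-1}(GL_\infty(\C))\cong\mathbb Z$ and of $\widetilde K(\Sp^{n-1})\cong\mathbb Z$, respectively \cite{ABS}. So in every dimension some $T(o)$ has a kernel.
\end{proof}

We use the function $g$ of \cite{AB1,BL}. Fix $k\ge0$ and $R>0$. Let $\alpha^2<\beta^2$ be the first two Dirichlet eigenvalues of the ball of radius $R$ in the simply connected space of curvature $-k^2$. The corresponding eigenfunctions are $z(r)$ and $y(r)\omega_i$, where $z,y>0$ and $z'<0$ on $(0,R)$. Normalize them by $y'(R)=z'(R)$ and set
$$\Lambda=\beta^2-\alpha^2,\qquad \zeta=-\frac{z'}{z},\qquad
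g=\begin{cases}y/z,& r<R,\\ 1,& r\ge R.\end{cases}$$
Since the zeros at $R$ are simple, $g$ is smooth on $[0,R]$. For $f\in H^1(M)$ define
$$q_\alpha(f)=\int|\nabla f|^2-\alpha^2f^2,\qquad q_\beta(f)=\int|\nabla f|^2-\beta^2f^2,$$
$$D(f)=q_\alpha(f)-\sum_{i=1}^n q_\beta(g\,\omega_if).$$

The following lemma takes the place of Chiti's theorem. Notice that $f$ is not required to solve any equation.

\begin{lemma}\label{deficit}
The function $g$ is increasing on $[0,R]$, $g'(R)=0$, and $\Lambda>(n-1)/S_k(R)^2$. If the sectional curvature of $M$ is at most $-k^2$, then for all $f\in H^1(M)$
\begin{equation}\label{D}
\begin{split}
D(f)\ge{}&\int_{B_R}\Big[(1-g^2)|\nabla f+\zeta f\nabla r|^2+g^2\Big(\frac{n-1}{S_k^2}-|\nabla\omega|^2\Big)f^2\Big]\\
&+\int_{M\setminus B_R}\big(\Lambda-|\nabla\omega|^2\big)f^2 .
\end{split}
\end{equation}
In particular $D(f)\ge0$.
\end{lemma}

\begin{proof}
Write $S=S_k$ and $\delta\phi=\phi'+(n-1)S'\phi/S$. The equations of $z$ and $y$ give
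\begin{equation}\label{ode}
\delta\zeta=\zeta^2+\alpha^2,\qquad \delta(g')=2\zeta g'+\Big(\frac{n-1}{S^2}-\Lambda\Big)g .
\end{equation}
As $\zeta$ has a pole at $R$, we have $g'(R)=0$. The function $S^{n-1}z^2g'$ vanishes at $0$ and $R$, and its derivative has the sign of the strictly decreasing function $(n-1)/S^2-\Lambda$. The latter must therefore change sign in $(0,R)$, and $g'>0$ on $(0,R)$.

For \eqref{D} we may assume that $f\in C_c^\infty(M)$. Since $|\omega|=1$, the integrand of $D(f)$ is
$$(1-g^2)|\nabla f|^2-2gg'ff_r+\big(\beta^2g^2-\alpha^2-g'^2-g^2|\nabla\omega|^2\big)f^2 .$$
Outside $B_R$ this equals $(\Lambda-|\nabla\omega|^2)f^2$. Inside, let $F=gg'+(1-g^2)\zeta$. Then $F\ge0$, $F(0)=F(R)=0$ and, by \eqref{ode},
$$\delta F=g'^2+\frac{n-1}{S^2}g^2+(1-g^2)\zeta^2+\alpha^2-\beta^2g^2 .$$
Thus the integrand of $D(f)$ minus the bracket in \eqref{D} is $-2Fff_r-(\delta F)f^2$. By the divergence theorem, its integral over $B_R$ equals
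$$\int_{B_R}\Big(\Delta r-(n-1)\frac{S'}{S}\Big)Ff^2,$$
which is nonnegative by \eqref{comp}.
\end{proof}

For the rest of this section, $n\in\{2,3\}$ and $g,\zeta,\alpha,\beta,\Lambda,D$ refer to the \emph{Euclidean unit ball}. We fix the constants
$$(\gamma,\mu,\eta)=\big(\tfrac12,\tfrac34,1\big)\ \text{ if } n=2,\qquad
(\gamma,\mu,\eta)=\big(\tfrac25,\tfrac54,\tfrac56\big)\ \text{ if } n=3 .$$
For $n=2$ one has $2.404<\alpha<2.405$ and $3.831<\beta<3.832$. For $n=3$ one has $\alpha=\pi$ and $4.493<\beta<4.494$. Consequently $\Lambda>8$, $\alpha^2/n-2>\mu$ and
\begin{equation}\label{num}
\begin{array}{lll}
n=2:\quad&\beta^2/4-\alpha^2/2<4/5,\quad&\Lambda-\eta\alpha^2>3.1,\\[3pt]
n=3:&\beta^2/5-\alpha^2/3<3/4,&\Lambda-\eta\alpha^2>2.09 .
\end{array}
\end{equation}
On $0<r<1$ we write
$$t=r^2,\quad s=1-t,\quad h=\frac{g^2}{r^2},\quad h_0=1+s+\gamma s^2,\quad P=1-\gamma+\gamma s .$$

\begin{lemma}\label{bessel}
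On $0<r<1$ it holds that
$$1\le h\le h_0,\qquad 1-g^2\ge s^2P,\qquad \zeta\ge r\Big(\frac2s+\mu\Big).$$
\end{lemma}

\begin{proof}
Let $\nu=n/2-1$, $Z_l=j_{\nu,l}^2/\alpha^2$ and $Y_l=j_{\nu+1,l}^2/\beta^2$, so that $Z_1=Y_1=1$. By \cite[\S15.41, \S15.51]{Wa}, $z$ and $y$ are multiples of $\prod(1-t/Z_l)$ and $r\prod(1-t/Y_l)$, and
$$\sum_l\frac2{Z_l}=\frac{\alpha^2}{n},\qquad\sum_l\frac2{Y_l}=\frac{\beta^2}{n+2}.$$
Hence $\zeta=\sum 2r/(Z_l-t)\ge 2r/s+r(\alpha^2/n-2)$, which gives the last assertion.

Watson's formula \cite[\S15.6]{Wa} reads
$$\partial_\nu\log j_{\nu,l}=2\int_0^\infty K_0(2j_{\nu,l}\sinh x)\,e^{-2\nu x}\,dx .$$
As $K_0$ is decreasing, $j_{\nu,l}/j_{\nu,1}$ decreases with $\nu$. So $1<Y_l<Z_l$ for $l\ge2$, and the numbers $p_i=2\sum_{l}(Y_l^{-i}-Z_l^{-i})$ are positive. The product formulas and $h(1)=1$ give
$$\log h=\sum_{i\ge1}p_i\frac{1-t^i}{i},\qquad \frac{rg'}{g}=1-\sum_{i\ge1}p_it^i .$$
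Thus $h\ge1$, and $\sum p_i=1$ because $g'(1)=0$. Since $(1-t^i)/i$ decreases with $i$,
$$\log h\le p_1s+(1-p_1)\frac{1-t^2}{2}=s-\frac{1-p_1}{2}s^2,\qquad p_1=\frac{\beta^2}{n+2}-\frac{\alpha^2}{n}.$$

For $n=2$, \eqref{num} gives $\log h\le s-s^2/10$. The function $\log h_0-s+s^2/10$ vanishes at $s=0$ and has derivative $s(1-s)(2-s)/(10h_0)\ge0$.

For $n=3$, \eqref{num} gives $\log h\le s-s^2/8$. The function $\log h_0-s+s^2/8$ has derivative $s(1-s)(1-2s)/(20h_0)$, so its minimum on $[0,1]$ is attained at an endpoint. Its values there are $0$ and $\log2.4-7/8$, and $\log 2.4=0.8754\ldots>7/8$.

In both cases $h\le h_0$, and then $1-g^2\ge1-th_0=s^2P$.
\end{proof}

Henceforth in this section $M$ has constant curvature $-k^2\le0$. We write $S=S_k$ and $\rho=r/S$, so that $\rho\le1$ is nonincreasing. The curvature is at most zero, so Lemma \ref{deficit} applies with the Euclidean unit ball as model, while $|\nabla\omega|^2=(n-1)/S^2$.

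A function has \emph{degree} $\ell$ if its restriction to each sphere centered at $o$ is a spherical harmonic of degree $\ell$. For $\ell\ge1$ put
$$L=\ell(\ell+n-2),\quad L'=L-(n-1),\quad d_\ell=2+\eta L',\quad c_\ell=\frac{4L}{d_\ell+2(n-2)} .$$
Explicitly, $c_\ell=4L/(L+1)$ if $n=2$ and $c_\ell=4.8L/(L+2.8)$ if $n=3$. Observe that $c_1=2$ and $c_\ell<4/\eta$. Also $d_\ell\ge2\ell$, since $L'=(\ell-1)(\ell+n-1)$.

\begin{lemma}\label{hardy}
If $f\in H^1(M)$ has degree $\ell\ge1$, then
\begin{align}
D(f)&\ge c_\ell\int\frac{g^2}{S^2}f^2+\frac1{20}\int_{r>1}f^2,\label{ha}\\
D(f)+\eta\,q_\alpha(f)&\ge d_\ell\int\frac{g^2}{S^2}f^2+\frac1{20}\int_{r>1}f^2.\label{hb}
\end{align}
\end{lemma}

\begin{proof}
By density we may take $f$ smooth with compact support. Then $f=O(r)$ near $o$.

\medskip
\noindent\emph{Step 1: the unit ball.} Let $D_1(f)$ be the integral over $B_1$ in \eqref{D}. By Lemma \ref{bessel},
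$$D_1(f)\ge\int_{B_1}\rho^2s^2P\Big[(f_r+\zeta f)^2+\frac Ltf^2\Big]+(n-1)(1-\rho^2)f^2 .$$
For $\theta\in\{1,2\}$ let $Q=s+\theta t$ and $X=sPQ/r\ge0$. Completing a square,
$$s^2P(f_r+\zeta f)^2\ge2Xff_r+\Big(2X\zeta-\frac{PQ^2}{t}\Big)f^2 .$$
We integrate the term $2Xff_r$ by parts against the measure $\rho^2dV=\rho^{3-n}r^{n-1}dr\,d\omega$. There are no boundary terms. The derivative of $\rho^{3-n}$ contributes a nonnegative term, because $n\le3$. Using also
$$X'+\frac{n-1}{r}X=-2\frac{d}{ds}(sPQ)+(n-2)\frac{sPQ}{t}$$
and the lower bound for $\zeta$, we obtain
\begin{equation}\label{D1}
D_1(f)\ge\int_{B_1}\Big[\rho^2\Big(W_\theta+\frac{L's^2P}{t}\Big)+(n-1)(1-\rho^2)\Big]f^2,
\end{equation}
where
$$W_\theta=2\frac{d}{ds}(sPQ)+2PQ(2+\mu s)-\theta P\big(Q+(n-1)s\big).$$
These are the following polynomials; all decimal coefficients are exact.
$$\begin{array}{c|l|l}
 & W_1 & W_2\\ \hline
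n=2 & 2.5+3.75s+0.25s^2 & 4+3.5s-4.25s^2-0.75s^3\\
n=3 & 3+3.1s+0.2s^2 & 4.8+1.8s-4.3s^2-s^3
\end{array}$$
In both cases $W_1\ge2h_0+n-2$ on $[0,1]$. Since $\rho^2h=g^2/S^2$, it follows that
\begin{equation}\label{D2}
D_1(f)\ge\int_{B_1}\Big(2\frac{g^2}{S^2}+n-2\Big)f^2 .
\end{equation}

We claim that, for $\ell\ge2$,
\begin{equation}\label{claim}
W_2+\frac{L's^2P}{t}\ge c_\ell h_0 .
\end{equation}
For such $\ell$ we have $L'(4/\eta-c_\ell)\ge\tau$, where $\tau=2.4$ if $n=2$ and $\tau=6$ if $n=3$. Hence
$$\frac{L's^2P}{t}+\Big(\frac4\eta-c_\ell\Big)h_0\ge s\sqrt{4\tau Ph_0/t}.$$
Writing $4h_0/\eta-W_2=sG$, it suffices to show that $4\tau Ph_0/t\ge G^2$. We expand $1/t=\sum_{i\ge0}s^i$.

For $n=2$ we have $G=0.5+6.25s+0.75s^2$ and
\begin{align*}
4\tau Ph_0/t&\ge4.8+14.4s+21.6s^2+24s^3+24s^4,\\
G^2&\le0.25+6.25s+40s^2+10s^3+s^4 .
\end{align*}
The difference is at least $s(8-19s+14s^2)\ge0$. For $n=3$ we have $G=3+6.22s+s^2$ and
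\begin{align*}
4\tau Ph_0/t&\ge14.4+38.4s+53.76s^2+57.6s^3+57.6s^4,\\
G^2&\le9+38s+45s^2+13s^3+s^4 .
\end{align*}
This proves \eqref{claim}.

By \eqref{D2} when $\ell=1$, and by \eqref{D1} and \eqref{claim} when $\ell\ge2$, we get $D_1(f)\ge c_\ell\int_{B_1}g^2S^{-2}f^2$. For $r>1$ we have $g=1$ and $\Lambda-(n-1+c_\ell)/S^2>1$. So \eqref{ha} follows from \eqref{D}.

\medskip
\noindent\emph{Step 2: a lower bound for the Dirichlet integral.} Define a positive continuous function $\psi$ on $(0,\infty)$, and a function $V$, by the table below. The constant $c$ is chosen to make $\psi$ continuous, and $\kappa=2.95$.
$$\begin{array}{c|cc|cc}
 & \psi\ \ (r<1) & \psi\ \ (r>1) & V\ \ (r<1) & V\ \ (r>1)\\ \hline
n=2 & J_1(\alpha r) & c/r & \alpha^2 & 0\\[2pt]
n=3 & r^{-1/2}J_{3/2}(\kappa r) & ce^{-3r/2} & \kappa^2 & -\frac94+\frac3r+\frac2{r^2}
\end{array}$$
Away from $r=1$ we have $-\psi''-\frac{n-1}{r}\psi'+\frac{n-1}{r^2}\psi=V\psi$. Moreover $\psi'(1^-)\ge\psi'(1^+)$. For $n=2$ this is an equality, since $J_0(\alpha)=0$. For $n=3$ we use $-\cot\kappa\le1/(\pi-\kappa)<1/0.19$ to get
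$$\frac{\psi'(1^-)}{\psi(1)}=\frac{\kappa^2}{1-\kappa\cot\kappa}-2>\frac{8.7}{17}-2>-\frac32 .$$
So $r^{(n-1)/2}\psi$ is a positive weak supersolution for $-\partial_r^2+\frac{n^2-1}{4r^2}-V$. Applying Picone's inequality to $\phi=S^{(n-1)/2}f$ gives
$$\iint\Big(\phi_r^2+\frac{n^2-1}{4r^2}\phi^2\Big)dr\,d\omega\ge\iint V\phi^2\,dr\,d\omega .$$
On the other hand,
$$\int|\nabla f|^2=\iint\Big[\phi_r^2+\Big(\frac{(n-1)^2k^2}{4}+\frac{n^2-1}{4S^2}+\frac{L'}{S^2}\Big)\phi^2\Big]dr\,d\omega .$$
The elementary inequality $\sinh^{-2}x\ge x^{-2}-1/3$ gives $S^{-2}\ge r^{-2}-k^2/3$. As $3(n-1)^2\ge n^2-1$, we conclude that
\begin{equation}\label{dir}
\int|\nabla f|^2\ge\int\Big(V+L'\frac{g^2}{S^2}\Big)f^2 .
\end{equation}

For $r<1$ we have $\eta(V-\alpha^2)\ge-(n-2)$, since $\kappa^2>\pi^2-6/5$. For $r>1$, \eqref{num} shows that $\Lambda+\eta(V-\alpha^2)$ exceeds $3.1$ if $n=2$, and exceeds $0.2+25/(6r^2)$ if $n=3$. In both cases
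$$\Lambda-\frac{n-1}{S^2}+\eta(V-\alpha^2)\ge\frac2{S^2}+\frac1{20}\qquad\text{for } r>1 .$$
Together with \eqref{D}, \eqref{D2} and \eqref{dir}, these bounds give \eqref{hb}.
\end{proof}

Lemma \ref{deficit} controls the $n$ functions $g\omega_iu$ together, whereas Lemma \ref{center} concerns the single combination $g\sigma(\omega)u$. The two energies differ by an angular momentum term, which $D(u)$ alone does not control. The next proposition absorbs this term by treating one real component of $u$ differently from the others.

\begin{proposition}\label{key}
Let $v\in\C^2$ be a unit vector and let $u=av+b\in H^1(M;\C^2)$, where $a$ is real-valued and $\langle b,v\rangle=0$ pointwise. If $b$ has mean value zero on the sphere $\{r=1\}$, then
$$q_\beta\big(g\,\sigma(\omega)u\big)\le q_\alpha(a)+(1+\eta)\,q_\alpha(b)-\frac1{20}\int_{r>1}|u|^2 .$$
\end{proposition}

\begin{proof}
In the normal coordinates $x=r\omega$, let
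$$\Gamma=\sum_{i<j}\sigma_i\sigma_j(x_j\partial_i-x_i\partial_j).$$
This is the usual spin-orbit operator. It is symmetric on $L^2(\Sp^{n-1};\C^2)$ and satisfies
$$\Gamma^2+(n-2)\Gamma=-\Delta_{\Sp^{n-1}}.$$
It preserves degrees and vanishes in degree $0$. In degree $\ell\ge 1$ its eigenvalues are $\ell$ and $-(\ell+n-2)$.

For $i\ne j$ the matrix $\sigma_i\sigma_j$ is skew-symmetric with respect to $\langle\cdot,\cdot\rangle$, and $\omega_j\nabla\omega_i-\omega_i\nabla\omega_j=S^{-2}(x_j\partial_i-x_i\partial_j)$. Expanding the square, we find
$$|\nabla(g\sigma(\omega)u)|^2=\sum_i|\nabla(g\omega_iu)|^2+2\frac{g^2}{S^2}\langle u,\Gamma u\rangle .$$
Since $|g\sigma(\omega)u|=g|u|$, the assertion is equivalent to
\begin{equation}\label{goal}
2\int\frac{g^2}{S^2}\langle u,\Gamma u\rangle+\frac1{20}\int_{r>1}|u|^2\le D(a)+D(b)+\eta\,q_\alpha(b).
\end{equation}
All these forms are continuous on $H^1$, and different degrees are orthogonal for each of them. So we may assume that $a$ and $b$ have degree $\ell$.

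Suppose that $\ell=0$. Then $\Gamma u=0$ and $b$ vanishes on $\{r=1\}$. By \eqref{comp}, the positive function $z(r)$ satisfies $\Delta z+\alpha^2z\le0$ in $B_1$, so
\begin{equation}\label{cheng}
\lambda_1(B_1)\ge\alpha^2,\quad\text{with strict inequality if } k>0 .
\end{equation}
Hence $q_\alpha(b)\ge-\alpha^2\int_{r>1}|b|^2$. Now \eqref{goal} follows from \eqref{D}, because $\Lambda-(n-1)-\eta\alpha^2>1/20$ by \eqref{num}.

Suppose that $\ell\ge1$. By Lemma \ref{hardy}, it suffices to prove for each fixed $r$ that
\begin{equation}\label{sphere}
2(u,\Gamma u)\le c_\ell\|a\|^2+d_\ell\|b\|^2,
\end{equation}
with the real inner product and the norm of $L^2(\Sp^{n-1};\C^2)$. If $a=0$, this follows from $d_\ell\ge2\ell$. Otherwise let $e_1=av/\|a\|$. As $a$ is real and $\langle v,\sigma_i\sigma_jv\rangle=0$ for $i\neq j$, we have $(e_1,\Gamma e_1)=0$, and therefore $\|\Gamma e_1\|^2=L$. So $e_2=L^{-1/2}\Gamma e_1$ is a unit vector orthogonal to $e_1$, and
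$$\Gamma e_2=\sqrt L\,e_1-(n-2)e_2 .$$
Thus $\Gamma$ preserves the plane spanned by $e_1,e_2$ and its orthogonal complement. Write $b=\xi e_2+b'$ with $\xi\in\R$ and $b'\perp e_1,e_2$. Then
\begin{align*}
2(u,\Gamma u)&\le4\sqrt L\,\|a\|\,\xi-2(n-2)\xi^2+2\ell\|b'\|^2\\
&\le c_\ell\|a\|^2+\Big(\frac{4L}{c_\ell}-2(n-2)\Big)\xi^2+d_\ell\|b'\|^2 .
\end{align*}
The coefficient of $\xi^2$ is $d_\ell$, which proves \eqref{sphere}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Since $\lambda_m(U)$ is the infimum of $\lambda_m(\Omega)$ over the bounded open sets $\Omega\subset U$, we may assume that $U$ is bounded. Rescale the metric so that $\lambda_m(U)=\alpha^2$; the curvature remains constant and nonpositive. Let $E\subset H_0^1(U)$ be the real span of the first $m$ eigenfunctions, extended by zero. Then
\begin{equation}\label{neg}
q_\alpha(f)\le0\quad\text{for all } f\in E .
\end{equation}

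Lemma \ref{center} provides a center $o$ and $0\ne u\in E\otimes\C^2$ such that the components of $w=g\sigma(\omega)u$ are orthogonal to $E$. They belong to $H_0^1(U)$, because the functions $g\omega_i$ are Lipschitz, and $w\ne0$. Hence
\begin{equation}\label{ray}
\big(\lambda_{m+1}(U)-\beta^2\big)\int|w|^2\le q_\beta(w).
\end{equation}

Choose a unit vector $v\in\C^2$ such that the mean value of $u$ on $\{r=1\}$ is a real multiple of $v$. Put $a=\langle u,v\rangle$ and $b=u-av$. Then $b$ has mean value zero on that sphere. Moreover $a$ and all real components of $b$ belong to $E$. Proposition \ref{key} and \eqref{neg} give
\begin{equation}\label{end}
q_\beta(w)\le-\frac1{20}\int_{r>1}|u|^2\le0 .
\end{equation}
By \eqref{ray}, $\lambda_{m+1}(U)\le\beta^2=C_n\lambda_m(U)$.

Suppose now that $U$ is bounded and connected and that equality holds. By \eqref{ray} and \eqref{end}, $u$ vanishes outside $B_1$. A nonzero real component $f$ of $u$ then lies in $H_0^1(B_1)$ and has $q_\alpha(f)\le0$. By \eqref{cheng}, $k=0$ and $f$ is a multiple of $z$ extended by zero.

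This function is not smooth at any point of $\partial B_1$, while the elements of $E$ are smooth in $U$. So $U$ does not meet $\partial B_1$ and, being connected, lies in $B_1$. Since $z\in H_0^1(U)$ is positive in $B_1$, the set $B_1\setminus U$ has zero capacity. Therefore $U$ has the same eigenvalues as $B_1$, and $\lambda_m(U)=\alpha^2$ forces $m=1$. \hfill$\square$

\bigskip

\noindent{\bf Remark:} The inequality of Theorem \ref{main} also holds for $-\Delta+\mathcal V$, where $\mathcal V\ge0$ is locally bounded. Indeed, since $g\le1$, Proposition \ref{key} remains true when $\int\mathcal Vf^2$ is added to both $q_\alpha(f)$ and $q_\beta(f)$.

\section{Application to Hadamard manifolds}

Lemmas \ref{center} and \ref{deficit} need only an upper bound for the curvature. They extend the theorems of \cite{AB1} and \cite{BL}, with no loss, to variable curvature.

\begin{theorem}\label{had}
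Let $M$ be a Hadamard manifold of dimension $n\ge2$ with sectional curvature at most $-k^2\le0$, and let $U\subset M$ be a nonempty bounded open set. Let $B$ be a ball in the simply connected $n$-dimensional space of curvature $-k^2$ with $\lambda_1(B)=\lambda_1(U)$. Then
$$\lambda_2(U)\le\lambda_2(B).$$
If $U$ is connected, equality holds only when $U$ is, up to a set of zero capacity, a geodesic ball isometric to $B$.
\end{theorem}

\begin{proof}
The ball $B$ exists because $\lambda_1(U)>(n-1)^2k^2/4$, by McKean's inequality. Define $g,\alpha,\beta,D$ using $B$, let $R$ be its radius, and let $f$ be a first eigenfunction of $U$.

Apply Lemma \ref{center} with $E=\R f$. It says that $\sigma(\xi)$ is singular for the vector $\xi=\int g\,\omega f^2$, so $\xi=0$. Thus every $g\omega_if$ is orthogonal to $f$. Since $q_\alpha(f)=0$, Lemma \ref{deficit} gives
$$\big(\lambda_2(U)-\beta^2\big)\int g^2f^2\le\sum_iq_\beta(g\omega_if)=-D(f)\le0 .$$

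If equality holds, all the terms in \eqref{D} vanish. Then $f=0$ outside $B_R$, $f$ is a nonzero multiple of $z(r)$ in $B_R$, and $|\nabla\omega|^2=(n-1)/S_k^2$ in $B_R$. So $B_R$ is isometric to $B$, and we conclude as in the proof of Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{cor}
Let $U$ be a nonempty open subset, possibly of infinite volume, of a Hadamard manifold of dimension $n\ge2$. Then
$$\lambda_2(U)\le C_n\lambda_1(U)\quad\text{and}\quad\lambda_4(U)\le C_n\lambda_2(U).$$
In particular \eqref{ppw} holds for $m\le3$. If $n\ge3$, then for every $m\ge 1$
$$\lambda_{m+1}(U)\le\Big(1+\frac{2\sqrt{n-1}}{n-2}\Big)^2\lambda_m(U).$$
\end{corollary}

\begin{proof}
We may assume that $U$ is bounded. The first inequality is Theorem \ref{had} with $k=0$.

For the second we argue as in \cite{AB2}. There are disjoint open sets $U_\pm\subset U$ with $\lambda_1(U_\pm)\le\lambda_2(U)$. If one of the first two eigenfunctions changes sign, take the sets where it is positive and negative. Otherwise take the sets where these two orthogonal eigenfunctions do not vanish. Then
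$$\lambda_4(U)\le\max_\pm\lambda_2(U_\pm)\le C_n\lambda_2(U).$$

For the last one, apply Lemma \ref{center} with $g\equiv1$ to the span of the first $m$ eigenfunctions, and let $w=\sigma(\omega)u$. By \eqref{comp},
$$|w|=|u|,\qquad|\nabla w|\le|\nabla u|+\sqrt{n-1}\,\frac{|u|}{r}.$$
The bound $\Delta r\ge(n-1)/r$ yields Hardy's inequality $\|u/r\|_2\le\frac2{n-2}\|\nabla u\|_2$. Hence the components of $w$ lie in $H_0^1(U)$, and
$$\sqrt{\lambda_{m+1}(U)}\,\|w\|_2\le\|\nabla w\|_2\le\Big(1+\frac{2\sqrt{n-1}}{n-2}\Big)\sqrt{\lambda_m(U)}\,\|w\|_2 .\qedhere$$
\end{proof}

By \cite{DL}, a complete simply connected manifold of negative curvature has discrete spectrum if its sectional curvature tends to $-\infty$ at infinity. Its eigenfunctions obey the universal bound of \cite{BKT}. Corollary \ref{cor}, with $U=M$, gives universal bounds for its eigenvalues, however fast the curvature decreases.

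\end{document}
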